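# A Deterministic $(\log m)^{1/2+o(1)}$-Competitive Algorithm for Bipartite Matching with Delays

Claude

*Autonomous unpublished manuscript*

## Abstract

In Min-cost Bipartite Perfect Matching with Delays (MBPMD), $m$ requests of two signs appear over time in a metric space. Each must be paired with a request of the other sign, and the algorithm pays for distance and for waiting.

The best known competitive ratio is $O(\log m)$, due to Kuo. The best known lower bound is $\Omega(\sqrt{\log m/\log\log m})$, due to Ashlagi et al., and it holds for randomized algorithms on a line.

We give a deterministic $(\log m)^{1/2+o(1)}$-competitive algorithm for arbitrary metric spaces. It is told neither the space nor $m$. This determines the optimal exponent of $\log m$, with or without randomization, and shows that bipartite matching with delays is strictly easier than its non-bipartite counterpart.

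## 1 Introduction

A ride-hailing service sees passengers and drivers appear throughout the day. It can send each passenger the nearest free driver at once, or hold the request in the hope that a closer driver turns up. The first policy wastes travel and the second wastes time.

Emek, Kutten and Wattenhofer [12] modelled this tension as Min-cost Perfect Matching with Delays (MPMD), where any two requests may be paired. Its two-sided version is MBPMD [2, 3]. In unknown metric spaces, both problems long had only polynomial guarantees. Dufay and Wattenhofer [11] broke this barrier for MPMD with a deterministic $O(\log^5 m)$-competitive algorithm. They asked whether the gap to the lower bound can be closed, whether randomization helps, and what can be done in the bipartite case.

Deterministic $O(\log m)$-competitive algorithms have since been found for MPMD [1, 15] and for MBPMD [15]. For MPMD this is within a factor $\log\log m$ of the lower bound $\Omega(\log m/\log\log m)$ of Ashlagi et al. [2]. For MBPMD their lower bound is only $\Omega(\sqrt{\log m/\log\log m})$, so a quadratic gap remained.

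### 1.1 Our contribution

We show that the lower bound has the right exponent.

**Theorem 1.** *There is a deterministic $(\log m)^{1/2+o(1)}$-competitive algorithm for MBPMD. It works in every metric space and needs no advance knowledge of the space or of $m$.*

The optimal deterministic and randomized ratios are therefore both $(\log m)^{1/2+o(1)}$. Neither randomization nor knowledge of the metric improves the worst-case ratio by more than $(\log m)^{o(1)}$. We make no claim about running time: the algorithm solves fixed-point and concave minimization problems.

### 1.2 Related work

On a known $N$-point metric, randomized $O(\log N)$-competitive algorithms follow from tree embeddings [2, 3]. The lower bounds of [2] use $\Theta(N)$ requests on $N$ points of a line, which gives the bounds in $m$ quoted above. Before [15], the deterministic ratios for MBPMD were $O(m)$ [8] and $O(m^{0.59})$ [4] in general, and $O(\sqrt m\log^2 m)$ on a line [14]. Nonlinear delays are studied in [1, 5, 13]. Online matching on a line without delays has an $\Omega(\sqrt{\log m})$ lower bound [16].

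We use several known ideas:

- The time-augmented metric comes from [4, 9].
- Improving a flow with dual potentials is standard for transshipment [6, 18], and our update rule is online gradient descent [17].
- Bounding the distance between heat kernels by entropy growth follows Benjamini et al. [7]. Our tail estimate uses the exponential weights of Davies [10].
- Cancelling cycles is the classical way to round a flow offline.

### 1.3 Algorithm overview

**Lookahead:** We build a flow between the requests over at most $\log m$ distance scales. Decisions at a scale may look ahead by a polylogarithmic multiple of that scale. Removing the lookahead costs a factor $O(\log\log m)$.

**Fractional matching:** Solving each scale afresh costs $\mathrm{OPT}$ per scale. We instead take one gradient step per scale, so the total cost behaves like a regret. For this to work in an arbitrary metric, we smooth the gradients with random walks. The price of a walk is the volume growth at its scale, and these prices sum to $O(\log m)$.

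**Cancelling cycles:** To round the flow, we cancel cycles in its fractional part. The remaining difficulty lies in long paths carrying about half a unit, which can be rounded in either direction. We show that these paths are nearly straight and far from one another.

**Orienting paths:** Pieces of such a path are rounded before the whole path is known, and their directions should agree. New pieces follow a vote among earlier ones. A recursion over blocks of scales makes the disagreements cost only a factor $(\log m)^{o(1)}$.

## 2 Preliminaries

### 2.1 Metric space and parameters

Let $Z$ be the set of requests. A request $z$ has a location, an arrival time $t(z)$ and a sign $\mu(z)=\pm1$. Both signs occur equally often. Matching two opposite requests costs their distance plus both waiting times. The offline optimum $\mathrm{OPT}$ is the cheapest perfect matching when a pair costs its distance plus the difference of its arrival times [4].

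Fix an integer $n\ge1$. The symbols $\lesssim$ and $O(\cdot)$ hide factors depending only on $n$. We assume that the algorithm is given an integer $L$, large in terms of $n$, and a number $W>0$, with $m\le 2^L$ and $\mathrm{OPT}\le W$. Lemma 3 removes this assumption. Put
$$\rho=L^{40n},\qquad \ell_k=\rho^kW/2^L,\qquad h=\lceil\sqrt L\rceil,\qquad B=\lceil L^{1/(2n)}\rceil .$$
Let $r<L$ be the least integer with $\ell_r\ge\rho W$.

For distinct requests, let $d$ be their distance plus their time difference plus $\ell_0$. The optimal matching costs at most $2W$ under $d$. We write $d_e$ for the length of a pair $e$, and $\mathcal B(z,x)$ for a closed ball in $Z$.

### 2.2 Flows and plans

A flow $g$ assigns real values to directed pairs of requests, and reversing a pair negates its value. Its length is $\|g\|=\sum_e|g_e|d_e$, and $\partial g$ is its vector of net outflows. For a vector $p$ on $Z$, let $|p|$ be its $\ell_1$ norm. By linear programming duality,
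$$\|p\|_\lambda:=\min_g\big(\|g\|+\lambda|p-\partial g|\big)=\max\{\langle p,u\rangle : u\text{ is 1-Lipschitz},\ \|u\|_\infty\le\lambda\}.$$
Optimal flows use edges of length at most $2\lambda$, and can be taken integral if $p$ is.

The *date* of an edge is the arrival time of its earlier endpoint. A rule that produces a flow or vector is *$T$-causal* if, for every $t$, its part dated at most $t$ is determined by the requests arriving by time $t+T$. Ties are always broken by a fixed rule that uses only the data of the local problem being solved.

A *plan* is a sequence of flows $g_1,g_2,\dots$ such that $g_k$ is $\ell_{k+c}$-causal for a constant $c$. Its residuals are $p_k=\mu-\partial(g_1+\dots+g_k)$. It has *cost at most $F$* if
$$\sum_k\|g_k\|\le F\qquad\text{and}\qquad |p_k|\le F/\ell_k\quad\text{for all }k\ge1 .$$

The following lemma is proved in the appendix.

**Lemma 1.** *For every $O(\lambda)$-causal integer vector $p$ there is an $O(\lambda)$-causal integer flow $x$ with $\|x\|+\lambda|p-\partial x|\lesssim\|p\|_\lambda$.*

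## 3 Warmup: from plans to matchings

A *flow algorithm* releases integer flows online among the requests that have arrived. Its pending vector is $\mu$, restricted to these requests, minus the net outflow released so far. It pays the length of the released flows plus the time integral of the $\ell_1$ norm of the pending vector.

**Lemma 2.** *An integral plan of cost at most $F$, where $W\le F\le L^2W$, yields a flow algorithm of cost $O(F\log L)$.*

*Proof.* Let $\lambda_i=2^i\ell_0$. Let $k=k(i)$ be the largest index with $\ell_{k+c}\le\lambda_i$, or $0$ if there is none. Apply Lemma 1 to $p_k$ at scale $\lambda_i$ to get $x_i$. Set $f_i=g_1+\dots+g_k+x_i$ and $q_i=\mu-\partial f_i$. Then $f_i$ is $O(\lambda_i)$-causal, and
$$\|x_i\|+\lambda_i|q_i|\lesssim\|p_k\|_{\lambda_i}\le\sum_{j=k+1}^{k+c+2}\|g_j\|+F/\rho .$$
After $O(L)$ scales this forces the integer vector $q_i$ to vanish, and we stop. Each $k$ occurs $O(\log L)$ times. With $f_{-1}=0$, we get
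$$\sum_i\big(\|f_i-f_{i-1}\|+\lambda_i|q_i|\big)\lesssim F\log L .$$

Release each edge of $f_i-f_{i-1}$ at its date plus $T_i=C\lambda_i$, for a large constant $C$. At time $t$, the pending vector is the sum of three kinds of terms:

- $\mu$ restricted to the times $(t-T_0,t]$;
- each $q_i$ restricted to $(t-T_{i+1},t-T_i]$;
- one term for each edge of $f_i-f_{i-1}$ that straddles the time $t-T_i$.

Their norms integrate to at most $T_0m+\sum_iT_{i+1}|q_i|+\sum_i\|f_i-f_{i-1}\|$. ∎

The next lemma is a doubling argument, also proved in the appendix.

**Lemma 3.** *Let $R\ge1$ be nondecreasing. Suppose that for all large $L$ and all $W$ there is a deterministic flow algorithm that costs at most $R(L)W$ whenever $m\le2^L$ and $\mathrm{OPT}\le W$. Then MBPMD has a deterministic algorithm with ratio $O(R(L)\log L)$ for some $L=O(\log m)$.*

It remains to construct a cheap integral plan.

## 4 A fractional plan

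**Theorem 2.** *There is a plan of cost $O(BhW)$.*

### 4.1 Windows and weights

Choose $\tau$ uniformly in $[0,\ell_{r+2})$. For $0\le k\le r$, the *level-$k$ windows* are the sets of requests arriving in the intervals $\tau+\ell_{k+2}[j,j+1)$. These partitions are nested. Add $\ell_{k+1}$ to the distance of two requests for each level $k$ that separates them. In expectation, this at most doubles each distance.

In this section we fix $\tau$ and let $d$ denote the enlarged metric. Let $W'$ be $W$ plus the optimal matching cost in it, so that $\mathbb E W'\lesssim W$. We construct a plan of cost $O(BhW')$ and average it over $\tau$ at the end.

For $0\le s\le r$, compute an optimal integer flow $x_s$ for $\|\mu\|_{\ell_s}$. This can be done separately in each level-$s$ window. Define a measure $M_s$ on $Z$ by placing half the cost of each edge at each endpoint, and each penalty at its request. The total masses $W_s=\|\mu\|_{\ell_s}$ are nondecreasing and at most $W'$. Every request has mass at least $\ell_0/2$. With $M_{-1}=0$, put
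$$\bar M_s=M_s+M_{s-1},\qquad \kappa_s(z)=1+\log_2\frac{|\mathcal B(z,\rho^{1/2}\ell_s)|}{|\mathcal B(z,\rho^{-1/2}\ell_s)|}\le L+1 .$$

**Lemma 4.** $\sum_{s=0}^r\int\kappa_s\,d\bar M_s\lesssim LW'$.

*Proof.* The term $s=0$ is at most $(L+1)W'$. For $s\ge1$, let $w_s$ be the least majorant of $\kappa_s$ with Lipschitz constant $2(L+1)\rho^{1/2}/\ell_s$. Then $w_s\le L+1$. Moreover, $w_s(z)$ is bounded by the expression defining $\kappa_s(z)$ with the outer radius doubled and the inner radius halved. Telescoping gives $\sum_sw_s(z)\lesssim L$.

Let $\varphi$ be an optimal dual solution at level $s-1$, and let $w$ be $w_s$ or $L+1-w_s$. Along an edge, the change of $w\varphi$ is the mean of $w$ times the change of $\varphi$, up to an error $O(L\rho^{-1/2})d_e$. Complementary slackness gives
$$\int w\,dM_{s-1}-O(W'/L)\le\langle\mu,w\varphi\rangle\le\int w\,dM+O(W'/L),$$
where $M$ is either $M_s$ or the corresponding measure $M^*$ of an optimal matching.

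The choice $(w_s,M^*)$ bounds $\int w_s\,dM_{s-1}$ by $\int w_s\,dM^*+O(W'/L)$. The choice $(L+1-w_s,M_s)$ gives
$$\int w_s\,dM_s\le\int w_s\,dM_{s-1}+(L+1)(W_s-W_{s-1})+O(W'/L).$$
Summing over $s$ proves the lemma. ∎

We compare the algorithm with an offline flow that stays close to the weights $M_s$ at every scale. It is constructed in the appendix. We direct its edges so that $f_e\ge0$.

**Lemma 5.** *There are a constant $C_0$ and a flow $f$ with $\partial f=\mu$ and $\|f\|\lesssim W'$ such that, for all $0\le s\le r$ and all $\chi:Z\to[0,\rho^{1/2}]$,*
$$\sum_ef_e\min(d_e,\ell_s)\sum_{z\in e}\ \min_{\mathcal B(z,C_0\ell_s)}\chi\ \lesssim\ \int\chi\,dM_s+W' .$$

### 4.2 Smoothing

For $e=\{a,b\}$, write $\nabla y(e)=|y(a)-y(b)|/d_e$. For nonnegative weights $\nu$ on pairs, let $|\nu|$ be their sum and let $\mathcal E_\nu(y)=\sum_e\nu_e\nabla y(e)^2$. The associated bilinear form is $\mathcal E_\nu(\cdot,\cdot)$.

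Put $\sigma_s=h\ell_s$. A function is *tame* at level $s$ if it is $L^{n+3}$-Lipschitz on each level-$s$ window.

**Lemma 6.** *Let $0\le s\le r$ and $\sigma=\sigma_s$. Let $\nu^0$ be weights on pairs of length at most $\sigma$, with $|\nu^0|\le2^{O(L)}\ell_0$. Separately in each level-$s$ window, one can choose weights $\nu\ge\nu^0$ on such pairs and a Markov kernel $K$ such that:*

*(a) $|\nu|\lesssim|\nu^0|+\int\kappa_s\,d\bar M_s$.*

*(b) $\|\sqrt{K(a,\cdot)}-\sqrt{K(b,\cdot)}\|_2\le d(a,b)/\sigma$ whenever $d(a,b)\le\sigma$.*

*(c) $\sum_zK(a,z)e^{d(a,z)/\sigma}\le e^{O(L)}$ for all $a$.*

*(d) For tame $y$, the function $\vartheta(a)=\sigma^{-1}\big(\sum_zK(a,z)(y(z)-y(a))^2\big)^{1/2}$ satisfies*
$$\mathcal E_\nu(Ky)+\int\vartheta^2\,d\bar M_s\lesssim\mathcal E_\nu(y)+|\nu| .$$

*Proof.* Work in one window. If it has no pair of length at most $\sigma$, take $K$ to be the identity.

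Otherwise let $\ell'=\rho^{-1/2}\ell_s$, and scan the requests in decreasing order of $|\mathcal B(z,\ell')|$. If an earlier center lies within $2\ell'$ of $z$, let $c(z)$ be such a center. If not, make $z$ a center and set $c(z)=z$. The $\ell'$-balls around centers are disjoint, and $|\mathcal B(c(z),\ell')|\ge|\mathcal B(z,\ell')|$.

Let $A=|\nu^0|+\int\kappa_s\,d\bar M_s$. For a probability vector $\omega$ on the pairs of length at most $\sigma$, put
$$\nu=\nu^0+A\omega,\qquad \pi(a)=\bar M_s(a)+\frac1{4L}\sum_b\nu_{ab}.$$
This gives (a), and $\pi$ has total mass at most $2|\nu|$.

Let $X_t$ be the reversible walk that jumps from $a$ to $b$ at rate $\nu_{ab}/(\pi(a)d(a,b)^2)$, and let $P_t$ be its semigroup. Let $K_t(a,\cdot)$ be the law of $c(X_t)$ given $X_0=a$. Define $K$ as the average of $K_t$ over $t\in[0,\sigma^2]$. We prove (c) and (d) for every $\omega$, and then choose $\omega$ to obtain (b).

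*Property (c).* Let $v_t$ be the density of $X_t$ with respect to $\pi$, and put $w=e^{d(a,\cdot)/\sigma}v_t$. A pair $e=\{z,z'\}$ contributes
$$\frac{2\nu_e}{d_e^2}\Big(-(w(z)-w(z'))^2+(2\cosh\delta-2)\,w(z)w(z')\Big)$$
to the time derivative of $\int w^2d\pi$, for some $|\delta|\le d_e/\sigma\le1$. Since $\sum_b\nu_{zb}\le4L\pi(z)$, this derivative is at most $O(L/\sigma^2)\int w^2d\pi$. Thus $\int w^2d\pi\le e^{O(L)}/\pi(a)$ for $t\le\sigma^2$. The total mass of $\pi$ is at most $2^{O(L)}\pi(a)$, so Cauchy–Schwarz gives $\int w\,d\pi\le e^{O(L)}$. Passing to centers changes this by a constant factor.

*Property (d).* The spectral theorem gives
$$\mathcal E_\nu(P_ty)\le\mathcal E_\nu(y),\qquad \sum_a\pi(a)\,\mathbb E_a\big(y(X_t)-y(a)\big)^2\le2t\,\mathcal E_\nu(y),$$
and $\int_0^\infty\mathcal E_\nu(P_tv)\,dt\le\frac12\int v^2d\pi$ for every $v$. Apply the last bound to $v=y\circ c-y$, which is at most $\sigma$ in absolute value by tameness. The three bounds together give (d).

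*Property (b).* Let $H(t)=\sum_a\pi(a)\,\mathrm{Ent}(K_t(a,\cdot))$, using natural logarithms. Then $H(0)=0$, and
$$H'(t)=\sum_{\{a,b\}}\frac{\nu_{ab}}{d(a,b)^2}\sum_z\big(K_t(a,z)-K_t(b,z)\big)\ln\frac{K_t(a,z)}{K_t(b,z)} .$$
Put $D_{ab}=\|\sqrt{K(a,\cdot)}-\sqrt{K(b,\cdot)}\|_2^2/d(a,b)^2$. We have $(x-x')\ln(x/x')\ge4(\sqrt x-\sqrt{x'})^2$, and the right side is jointly convex. Hence
$$\sum_e\nu_eD_e\le H(\sigma^2)/(4\sigma^2).$$

We bound each entropy by a cross-entropy. Give every center the weight $2^{-L-1}$. To each center $z$ whose $\ell'$-ball lies in $\mathcal B(a,\rho^{1/2}\ell_s)$, add the weight $|\mathcal B(z,\ell')|/(2|\mathcal B(a,\rho^{1/2}\ell_s)|)$. These weights sum to at most $1$. By the tail bound just proved, the other centers have probability $o(1/L)$. So for $t=\sigma^2$,
$$\mathrm{Ent}(K_t(a,\cdot))\le1+\ln|\mathcal B(a,\rho^{1/2}\ell_s)|-\mathbb E_a\ln|\mathcal B(X_t,\ell')| .$$
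Since $\pi$ is stationary,
$$H(\sigma^2)\le\int\kappa_s\,d\pi\le\int\kappa_s\,d\bar M_s+|\nu|\le2A .$$
It follows that $\sum_e\omega_eD_e\le1/\sigma^2$ for every $\omega$.

The vector $D$ depends continuously on $\omega$. By Brouwer's theorem, some $\omega$ equals the projection of $\omega+D$ onto the simplex. This $\omega$ is supported on the largest coordinates of $D$. For it, $D_e\le1/\sigma^2$ for all $e$. ∎

We record some pointwise consequences for tame $y$. Clearly $|Ky-y|\le\sigma\vartheta$. By (c), $\vartheta$ is at most $O(L)$ times the Lipschitz constant of $y$. For every pair $e=\{a,b\}$,
$$\nabla Ky(e)\lesssim\min(1,\sigma/d_e)\big(\vartheta(a)+\vartheta(b)\big)+\min(1,d_e/\sigma)\,\nabla y(e).\tag{1}$$
For $d_e>\sigma$ this is the triangle inequality. For $d_e\le\sigma$, factor $K(a,\cdot)-K(b,\cdot)$ as a difference of squares, test it against $y-y(a)$, and use (b) and Cauchy–Schwarz. In particular, $K$ increases Lipschitz constants by a factor $O(L)$.

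Let $\Lambda$ be the Lipschitz constant of $y$ on $\mathcal B(a,CL\sigma)$, for a large constant $C$. If $d(a,a')\le\sigma$, then
$$\vartheta(a)\le\vartheta(a')+O\big(L\Lambda\,d(a,a')/\sigma\big)+1.\tag{2}$$
To see this, bound the $\ell_2$ norm of $(y-y(a'))(\sqrt{K(a,\cdot)}-\sqrt{K(a',\cdot)})$ by (b) inside the ball and by (c) outside it.

### 4.3 Blocks of levels

Split the levels $[0,hB^n)$ recursively into $B$ equal *blocks*, down to *leaves* of $h$ levels. Discard blocks that start after level $r$. There remain $O(h)$ blocks. The *gap* of a block $I=[k_I,k_I+h_I)$ is $[k_I-2h_I,k_I-h_I)$. The gaps of its children start at least $h_I/2$ levels after its own gap ends.

For each $s$ in the gap of $I$, apply Lemma 6 with $\nu^0$ equal to the weights of the parent of $I$, or zero for the root. Call the results $\nu_{I,s}$ and $K_{I,s}$. For $s<0$, keep $\nu^0$ and use the identity kernel, with $\vartheta=0$. Let $\nu_I$ and $K_I$ be the averages over the gap, and write $\mathcal E_I=\mathcal E_{\nu_I}$.

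Gaps of equal depth are disjoint. Lemmas 4 and 6(a), with induction on the depth, give
$$\sum_Ih_I|\nu_I|\lesssim LW'.\tag{3}$$

Suppose that each leaf $I$ receives an *input* $Y_I$ that is $O(h)$-Lipschitz on each level-$k_I$ window. Define $V_I=K_IY_I$. For a non-leaf $I$, let $Y_I$ be the sum of $V_J$ over its children $J$. Let $V$ be $V_I$ for the root. Each depth multiplies Lipschitz constants by $O(BL)$, so all kernels are applied to tame functions.

Consider a pair $e$ with $\ell_j\le d_e<\ell_{j+1}$. A level $s$ is *coarse* for $e$ if $s\ge j+2$, *critical* if $s\in\{j,j+1\}$, and *fine* otherwise. A block is *above* $e$ if its whole gap is coarse, *below* $e$ if all its own levels are fine, and *near* $e$ otherwise. Only $O(1)$ blocks are near $e$.

**Lemma 7.** *Let $f$ be the flow of Lemma 5. Let $E$ be a set of pairs $e$ for which the sum of $\nabla Y_I(e)$ over the leaves not above $e$ is $O(h)$. Then*
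$$\sum_{e\in E}f_ed_e\nabla V(e)\lesssim BhW'+\frac1h\sum_I\mathcal E_I(Y_I).$$

*Proof.* Let $\vartheta_{I,s}$ be the function of Lemma 6(d) for $Y_I$ and $K_{I,s}$. Let $\vartheta^-_{I,s}(z)$ be its minimum on $\mathcal B(z,C_0\ell_s)$. For $e\in E$, put
$$\Theta_I(e)=\frac1{h_I}\sum_{s}\sum_{z\in e}\vartheta_{I,s}(z),$$
where $s$ runs over the coarse levels in the gap of $I$. We bound the effect of one kernel $K_{I,s}$.

- If $s$ is fine, the kernel changes $Y_I$ by much less than $d_e$. So $\nabla K_{I,s}Y_I(e)\le\nabla Y_I(e)+1$.
- If $s$ is coarse, (1) gives $\nabla K_{I,s}Y_I(e)\lesssim1+\sum_{z\in e}\vartheta_{I,s}(z)$.
- If $s$ is critical, we use (1) together with $\vartheta_{I,s}(z)\lesssim\vartheta^-_{I,s}(z)+h\Lambda+1$. The latter follows from (2), because $L\ell_s/\sigma_s\le h$.

In the critical case, $\Lambda\lesssim h$ if $I$ is a leaf. Otherwise every child $J$ is above all pairs in $\mathcal B(z,CL\sigma_s)$, and the coarse case and (2) give $\Lambda\lesssim\sum_J(1+\Theta_J(e))$. The factor $h$ in front of $\Lambda$ is cancelled by the weight $1/h_I$ of the level $s$.

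If $I$ is below $e$, then $V_I$ differs from the sum of its leaf inputs by less than $d_e$. Let $\mathcal I(e)$ consist of the near blocks and their children, so $|\mathcal I(e)|\lesssim B$. Expanding from the root gives
$$\nabla V(e)\lesssim h+\sum_{I\in\mathcal I(e)}\big(1+\Theta_I(e)\big)+\sum_{I,\ s\text{ critical}}\ \sum_{z\in e}\min\Big(1,\frac{\sigma_s}{d_e}\Big)\frac{\vartheta^-_{I,s}(z)}{h_I}.$$
The last sum has $O(1)$ terms.

Apply $x\le h+x^2/h$ to each $\Theta_I(e)$ and each $\vartheta^-_{I,s}(z)/h_I$. Multiply by $f_ed_e$ and sum. The terms without squares contribute $O(BhW')$.

For a coarse level, $d_e<\ell_{s-1}$. By (2), $\vartheta_{I,s}(z)$ exceeds its minimum on $\mathcal B(z,C_0\ell_{s-1})$ by at most $2$, so we can use Lemma 5 at level $s-1$. For a critical level, $\min(d_e,\sigma_s)\le h_I\min(d_e,\ell_s)$, so we can use Lemma 5 at level $s$. In both cases we take $\chi=\vartheta_{I,s}^2\le\rho^{1/2}$. By Jensen's inequality and Lemma 6(d), the squares contribute at most a constant times
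$$\frac1h\sum_I\frac1{h_I}\sum_s\Big(\int\vartheta_{I,s}^2\,d\bar M_s+W'\Big)\lesssim\frac1h\sum_I\big(\mathcal E_I(Y_I)+|\nu_I|+W'\big).$$
The lemma follows from (3). ∎

### 4.4 Gradient descent

For a level $k$, let $T_k$ be the product of the kernels $K_I$ over the blocks containing $k$, with the leaf applied first. For $I\ni k$, let $T_{I,k}$ be the part of this product strictly below $I$ in the block tree. Let $\eta=C/h$ for a large constant $C$.

**DESCENT.** For $k=0,\dots,r$:

1. For each block $I\ni k$, let $Y_{I,k}=\sum_{j\in I,\,j<k}T_{I,j}u_j$.
2. Define the vector $q_k$ by requiring, for all functions $u$,
$$\langle q_k,u\rangle=\langle\mu,T_ku\rangle-\eta\sum_{I\ni k}\mathcal E_I(Y_{I,k},T_{I,k}u).$$
3. Let $u_k$ be an optimal dual solution for $\|q_k\|_{\ell_k}$, chosen separately in each level-$k$ window.

We have $q_0=\mu$. On each level-$k$ window, $q_k$ depends only on that window and has the same sum as $\mu$.

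*Proof of Theorem 2.* Let $\beta_k=|\nu_I|$ for the leaf $I\ni k$. Suppose that $u$ is 1-Lipschitz on each level-$k$ window. The weights increase from parent to child, so repeated use of Lemma 6(d) gives
$$\mathcal E_I(T_{I,k}u)\lesssim\beta_k\qquad\text{for all }I\ni k.\tag{4}$$

*Residuals.* Stop the process before any level $k'\le r+1$, and give each leaf the sum of its functions $u_k$ so far as input. The resulting functions $Y_I$ are the current sums of step 1. Expanding their energies gives
$$\sum_{k<k'}\|q_k\|_{\ell_k}=\langle\mu,V\rangle-\frac\eta2\sum_I\mathcal E_I(Y_I)+\frac\eta2\sum_{k<k'}\sum_{I\ni k}\mathcal E_I(T_{I,k}u_k).$$
The last term is $O(hW')$ by (3) and (4). Since $\nabla u_k(e)\le\min(1,2\ell_k/d_e)$, Lemma 7 applies to all pairs and bounds $\langle\mu,V\rangle=\langle\partial f,V\rangle$. For large $C$ we obtain
$$\sum_{k<k'}\|q_k\|_{\ell_k}+\frac1h\sum_I\mathcal E_I(Y_I)\lesssim BhW'.\tag{5}$$

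*Movement.* Let $g_k'$ be a shortest flow inside the level-$k$ windows with $\partial g_k'=q_{k-1}-q_k$. Its length is the maximum of $\langle q_{k-1}-q_k,u\rangle$ over all $u$ that are 1-Lipschitz on each such window.

If $k-1$ and $k$ lie in one leaf, this pairing equals $\eta\sum_I\mathcal E_I(T_{I,k}u_{k-1},T_{I,k}u)\lesssim\beta_k/h$. These terms sum to $O(hW')$.

At a change of leaf, we compare both vectors with $\mu$. By (4), (5) and Cauchy–Schwarz,
$$\langle\mu-q_k,u\rangle\le\langle\partial f,u-T_ku\rangle+O(BW'+\beta_k).$$
Edges between different level-$k$ windows contribute $O(W')$ to the first term, because $|u-T_ku|\le\ell_k$. For the other edges, apply Lemma 7 with input $hu$ at the leaf of $k$ and zero elsewhere. With (4), this bounds their contribution by $O(BW'+\beta_k)$. There are $O(h)$ leaves, so (3) gives $\sum_k\|g_k'\|\lesssim BhW'$.

*The plan.* Let $\hat x_k$ be an optimal flow for $\|q_k\|_{\ell_k}$, except that $\hat x_0=0$. For $1\le k\le r$, put $g_k=g_k'+\hat x_k-\hat x_{k-1}$. This flow is $\ell_{k+2}$-causal, and the residual is $q_k-\partial\hat x_k$. By (5), the required bounds hold with $F\lesssim BhW'$.

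Average these flows over $\tau$. This is a deterministic rule, and by convexity the bounds hold with $F\lesssim BhW$ in the original metric. Finally, Lemma 1 at scale $\ell_r$ gives an integer flow $x$ of length $O(W)$. Its residual vanishes because $\ell_r\ge\rho W$. Set $g_{r+1}=x-\sum_{k\le r}g_k$, and let all later flows be zero. ∎

## 5 Rounding algorithm

We return to the metric of Section 2.

**Theorem 3.** *Every plan of cost at most $F\lesssim LW$ can be turned deterministically into an integral plan of cost $O(L^{1/n}F)$.*

### 5.1 Overall structure

The algorithm runs in *rounds* $k\le2H$, where $H=B^{2n}$, so $L\le H\lesssim L$. Round $k$ has scale $\alpha_k=\ell_{4k}$. It takes in those edges of $g_1,\dots,g_{4k+1}$ that have length at most $\rho\alpha_k$ and were not taken earlier. The residual $\tilde p_k$ of all edges taken so far satisfies $|\tilde p_k|\le3F/(\rho\alpha_k)$.

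We maintain a multigraph $\Gamma_k$ on $Z$, with $\Gamma_0$ empty. Its edges have length at most $\rho\alpha_k$ and carry real *values* $\theta_e$ with $\partial\theta\equiv-\tilde p_k\pmod 1$. We then choose *lifts* $y_k(e)\equiv\theta_e\pmod1$. The integer vector
$$P_k=\tilde p_k+\partial y_k$$
will be the residual of the integral plan.

For bookkeeping, each edge $e$ carries a divisible set of *particles* of measure $d_e$. Each particle has a real *drift* $\delta$. Its *anchor* $\theta_e-\delta \bmod 1$ stays fixed throughout its life. A new edge gets new particles with anchor $0$ and drift equal to its value. Signed quantities always refer to the direction of the edge, and are negated if we reverse it.

Let $\langle\theta\rangle$ be the distance from $\theta$ to the nearest integer. The *potential* $\Phi$ is the integral over all particles of
$$\langle\theta\rangle(1-\langle\theta\rangle)+0.01|\theta|+\min(\delta^2,0.01^2).$$
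When $\theta$ and $\delta$ change by the same amount, this expression is concave between consecutive integer values of $\theta$.

### 5.2 Cancelling cycles

The following lemma is proved in the appendix. To *reduce* a value is to shift it by an integer into $[-\frac12,\frac12]$.

**Lemma 8.** *Let $\theta$ be a flow on a forest with $\sum_z\langle\partial\theta(z)\rangle\le N$. There are $O(N)$ edge-disjoint paths, meeting only at endpoints, with the following properties. The total variation of $\theta$ modulo $1$ is at most $0.01$ along each path, and at most $N$ along all paths together. The remaining edges have $\langle\theta\rangle<1/4$, and their reduced values have net outflow of $\ell_1$ norm $O(N)$.*

Such a path is *heavy* if one of its edges has $\langle\theta\rangle\ge0.39$. All its edges then have $\langle\theta\rangle\ge0.38$.

**UPDATE($k$).**

1. Add the edges taken in this round, with their flow values.
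2. Choose a cut time in each interval $[j\rho\alpha_k,(j+1)\rho\alpha_k)$. Consider the total $|\theta|$ of the edges straddling the cut, and the potential on edges with an endpoint within time $\alpha_k$ of it. Choose the cut so that both are at most three times their average over the interval. The cuts divide the requests into *slabs*.
3. In each slab, add an edge of value zero for every pair at distance at most $\alpha_k/\rho$. Add to the values and drifts inside the slab a real circulation that minimizes $\Phi$. Choose it so that the non-integer edges form a forest. Then reduce all values in the graph, leaving the drifts unchanged.
4. Apply Lemma 8 in each slab. Cut the heavy paths greedily into *arcs* of length at most $\alpha_k$. A longer edge forms an arc by itself. Shortcut each arc as described below.
5. Every particle with $|\delta|\ge0.01$ dies and is replaced by a particle of drift zero.

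The choice in step 3 is possible. A minimizer exists because $\Phi$ is coercive. Confine each value to an interval between consecutive integers that contains its value at this minimizer. The function $\Phi$ is concave on the resulting polytope, so it is minimized at a vertex. A vertex has no cycle of non-integer edges.

To *shortcut* an arc, direct its edges along it. Add a *chord* between its ends, with the value $\theta$ of its first edge. Replace each edge $e$ of the arc by a new copy of value $\mathrm{res}_e\in[-0.01,0.01]$, where $\mathrm{res}_e\equiv\theta_e-\theta$. Subtract $\mathrm{res}_e$ from the drifts of the old particles of $e$. A fixed fraction of the old particles dies, so that the rest have measure equal to the length of the chord. The rest move to the chord.

A particle is *heavy* if its anchor is at distance at least $0.4$ from the integers. After round $k$, heavy particles lie only on chords of that round or on straddling edges.

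### 5.3 Orienting paths

Split the rounds $[0,H)$ into blocks of depths $i=1,\dots,2n$, where a block of depth $i$ has $B^{2n+1-i}$ consecutive rounds. A block $J$ with first round $a$ has *horizon* $b=a+2|J|$.

Every heavy particle has a default label $s_0$. It is $+1$ if the anchor lies in $(0,\frac12]$ modulo $1$ at birth, and $-1$ otherwise. A block $J$ gives a label $s_J=\pm1$ to the heavy particles of $\Gamma_a$, and $s_J=0$ to those born later. Particles keep their labels when they move.

Let $J$ have depth $i$ and proper ancestors $J_1,\dots,J_{i-1}$. Its *inherited score* $\psi_k(e)$ is the average of $s_0+\sum_{j<i}4^{-j}s_{J_j}$ over the heavy particles of an edge $e\in\Gamma_k$.

The *location* $z_p$ of a particle $p$ of $\Gamma_a$ is the earlier endpoint of its edge. Let $\mathrm{sl}(p\mid p')\in[-1,1]$ be the change of $d(\cdot,z_{p'})$ along the edge of $p$, divided by the length of that edge. Put
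$$A(p,p')=-\,\mathrm{sl}(p\mid p')\,\mathrm{sl}(p'\mid p).$$
This equals $1$ for distinct edges that point the same way along a shortest path. Finally, set
$$q=8n^2,\quad G=L^{2/q},\quad M=\alpha_b/\rho^2,\quad \Lambda_j=MG^{q+1-j},\quad \zeta=4^{-i}/(100q).$$

**ORIENT($J$).** Start with labels $o_0=+1$. In pass $j=1,\dots,q$, start with no cells, and scan by date the edges of $\Gamma_a$ that carry heavy particles. Only heavy particles take part.

1. If the current location lies in the territory of a cell, take the oldest such cell, with its reference set $R$ and labels $\hat o$. Give each particle $p$ of the edge the label $o_j(p)=\operatorname{sign}\int_R\hat o(p')A(p,p')\,dp'$, where $\operatorname{sign}0=1$.
2. Otherwise the particles are *uncovered* and keep their labels $o_{j-1}$. If the uncovered particles within distance $\Lambda_j$ now have measure at least $M$, open a cell centered at the current location.
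3. The *reference set* $R$ of a new cell is a subset of these particles of measure $M$. Its *territory* consists of the requests whose average distance to $R$ is at most $10\Lambda_j$. Its labels $\hat o:R\to\{\pm1\}$ maximize $\iint\hat o(p)\hat o(p')A(p,p')$.
4. Choose between $\hat o$ and $-\hat o$ as follows. If one of them satisfies $\hat o\,\psi_a\ge3j\zeta$ on more than half of $R$, take it. We call this the *score test*. Otherwise take one that agrees with $o_{j-1}$ on at least half of $R$.

The output is $s_J=o_q$.

### 5.4 Choosing the lifts

Let $J_1,\dots,J_{2n}$ be the blocks containing a round $k<H$. The *final score* of $e\in\Gamma_k$ is the average of $s_0+\sum_j4^{-j}s_{J_j}$ over its heavy particles. We choose $y_k(e)$ in $(0,1)$ if this score is nonnegative, and in $(-1,0)$ otherwise. An edge without heavy particles gets its reduced value.

If $\langle\theta_e\rangle\le0.48$, all default labels on $e$ have the sign of its reduced value. Since $\sum_j4^{-j}<1$, the lift is then the reduced value.

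We now define the integer flow $z^k$ of round $k$. Consider an edge $e$ present during step 3. Let $y^-(e)$ be its previous lift, or its initial value if it is new. Let $\Delta_e$ be the circulation on $e$. Let $e'$ be its chord if it is shortcut. Otherwise let $e'=e$ and $\mathrm{res}_e=0$. Put
$$z^k_e=y^-(e)+\Delta_e-\mathrm{res}_e-y_k(e').$$
This is an integer, and $\partial z^k=P_{k-1}-P_k$.

## 6 Analysis of the algorithm

We first bound the potential and show that arcs are far apart. We then analyze ORIENT for one block, and finally sum over all blocks.

### 6.1 Algorithm properties

**Lemma 9.** *At all times $\Phi\lesssim F$. Over the whole run, the measure of the particles that die is $O(F)$, and so is the length of the integer flow removed by reductions. Round $k$ has $O(F/(\rho\alpha_k))$ heavy paths and $O(F/\alpha_k)$ arcs, and $|P_k|\lesssim F/\alpha_k$.*

*Proof.* Let $\Phi^*$ be the maximum of $\Phi$. Step 1 adds $O(F)$ over the whole run. The straddling edges of round $k$ have total $|\theta|$ at most $O(\Phi^*/(\rho\alpha_k))$. So the numbers $N$ of Lemma 8 sum over all slabs to $N_k\lesssim(F+\Phi^*)/(\rho\alpha_k)$.

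Step 3 does not increase $\Phi$, and each reduction releases potential proportional to the length of the flow it removes. Step 4 adds $O(\sum_ed_e|\mathrm{res}_e|)=O(\alpha_kN_k)$. Every death releases a constant amount per unit of measure. There are $O(L)$ rounds, so $\Phi^*\lesssim F+L(F+\Phi^*)/\rho$. This proves the first two statements and the bound on heavy paths.

Heavy paths have total length $O(\Phi)$, and two consecutive arcs together are longer than $\alpha_k$. This bounds the number of arcs.

Each arc, with its chord and copies, contributes $O(1)$ to $|\partial y_k|$. So does each path of Lemma 8 that is not heavy. All other edges contribute $O(N_k)$ together. ∎

An arc of round $k$ is *crowded* if it has a vertex $v$ with two properties. First, $v$ is at least $\alpha_k/\rho^{1/2}$ from both ends, measured along the arc. Second, $v$ is within distance $\alpha_k/\rho$ of a vertex of another arc in the same slab.

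**Lemma 10.** *The crowded arcs of a round have total length $O(F/\rho)$.*

*Proof.* For each crowded arc choose a witnessing pair, which we call a *rung*. Step 3 supplied an edge for this pair. A random two-coloring of the arcs shows that we can select a quarter of the crowded arcs so that no selected arc is the target of a selected rung. Let $N'$ be the number selected, and let $N$ be the number of heavy paths.

Consider the graph formed by the heavy paths and the selected rungs. At most $N$ rungs are bridges. A cycle through any other rung must follow its selected arc to one end. So the path edges that are not bridges have total length at least $(N'-N)\alpha_k/\rho^{1/2}$.

Take a uniformly random subgraph with all degrees even. It contains each non-bridge with probability $\frac12$. Orient it as a circulation of value $\frac12$, and add it to the minimizer of step 3. On a heavy path, $\langle\theta\rangle$ falls from at least $0.38$ to at most $0.12$, which saves at least $0.1$ per unit of length. Each rung costs $O(\alpha_k/\rho)$.

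Minimality gives $(N'-N)\rho^{1/2}\lesssim N'$. Hence $N'\lesssim N\lesssim F/(\rho\alpha_k)$. A crowded arc has an interior vertex, so its length is at most $\alpha_k$. ∎

Let $X(k,k')$ be the measure of the deaths in rounds $k+1,\dots,k'$. It also bounds the measure of the heavy particles born in these rounds. For a labeling $s$, let $\bar s_k$ be its average over the heavy particles of each edge of $\Gamma_k$, and put $\mathrm{Var}_k(s)=\int(s-\bar s_k)^2$. If $S$ is the set of heavy particles alive in both rounds $k\le k'$, then
$$\int_S(\bar s_k-\bar s_{k'})^2\le\mathrm{Var}_{k'}(s)-\mathrm{Var}_k(s)+C_1X(k,k')\tag{6}$$
for a constant $C_1$. Indeed, the edges of the two rounds induce nested partitions of $S$. If all averages are taken over $S$, Pythagoras gives equality without the last term. The other particles change each term by $O(X(k,k'))$. In particular, $\mathrm{Var}_k(s)+C_1X(0,k)$ is nondecreasing in $k$.

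### 6.2 Analysis of one block

Fix a block $J$ of depth $i$, with first round $a$ and horizon $b$. Define its *waste* as
$$w=w_J=\frac F{L^2}+\sum_{s\in\{s_0,s_{J_1},\dots,s_{J_{i-1}}\}}\big(\mathrm{Var}_b(s)-\mathrm{Var}_a(s)+(C_1+1)X(a,b)\big).$$

In an arc of round $b$, recursively replace each chord created after round $a$ by the arc it came from. This gives a *walk*, which we parametrize by arclength. The *excess* of a subwalk is its length minus the distance between its ends. Excess is superadditive. The excess of a whole walk equals the measure killed by its shortcuts. So the walks have total excess at most $w$ and total length $O(F)$.

Let $\bar\psi$ be the inherited score of the chord that replaces the arc. We direct each walk so that $\bar\psi\ge0$, and express all signs in this direction.

A heavy particle of $\Gamma_a$ is *regular* if it satisfies the following conditions.

1. It survives round $b$.
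2. Its edge in $\Gamma_{b-1}$ straddles no cut of round $b$ and has no endpoint within time $\alpha_b$ of one.
3. That edge lies on an arc that is not crowded, at least $\alpha_b/\rho^{1/2}$ along the arc from both ends.
4. Its edge in $\Gamma_a$ lies in no subwalk whose excess is more than half its length.
5. It has $|\psi_a-\bar\psi|\le\zeta$.

**Lemma 11.** *The heavy particles of $\Gamma_a$ that are not regular have measure $O(w)$. Regular particles on different walks are at distance at least $\alpha_b/(2\rho)>100\Lambda_1$.*

*Proof.* Condition 1 fails on measure at most $X(a,b)$. Edges of earlier rounds have length at most $\alpha_b/\rho^3=M/\rho$. By the choice of cuts and Lemmas 9 and 10, conditions 2 and 3 exclude a further measure $O(F/\rho^{1/2})$.

For condition 4, cover the offending edges by offending subwalks with overlap at most two. Their total length is at most four times the total excess. Condition 5 fails on measure $O(w)$ by (6).

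Consider regular particles on different walks. Their edges in $\Gamma_{b-1}$ are more than $\alpha_b/\rho$ apart, by conditions 2 and 3. Each location is within $O(\rho\alpha_{b-1})$ of that edge. ∎

**Lemma 12.** *There are step functions $f$ on the walks, with values $\pm1$, such that*
$$\text{measure}\{p\text{ regular}:s_J(p)\ne f(p)\}+M\cdot(\text{number of jumps of }f)\lesssim Gw .$$
*On every walk with $\bar\psi\ge(3q+1)\zeta$, we have $f\equiv+1$.*

*Proof.* Let $U_j$ be the set of regular particles uncovered in pass $j$, and let $U_{q+1}$ be the set of all regular particles. An interval of arclength $\Lambda_j$ contains measure $O(M)$ of $U_j$, because a cell covers the interval as soon as this measure reaches $M$. The same bound is trivial for $j=q+1$, with $\Lambda_{q+1}=M$.

We construct step functions $f_j$ such that $f_j\equiv+1$ whenever $\bar\psi\ge(3j+1)\zeta$. Let
$$E_j=\text{measure}\{p\in U_{j+1}:o_j(p)\ne f_j(p)\}+M\cdot(\text{number of jumps of }f_j).$$
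Take $f_0\equiv+1$. Since $\Lambda_1=L^2M$, we have $E_0\lesssim F/L^2\le w$. It suffices to show $E_j\lesssim E_{j-1}+Gw$, because $q$ is a constant.

*Cells.* Write $\Lambda=\Lambda_j$. A territory contains the $9\Lambda$-ball around its center and lies in the $11\Lambda$-ball. So centers are more than $9\Lambda$ apart, and reference sets are disjoint.

We only consider cells whose territory contains a regular particle. By Lemma 11, all regular particles within $11\Lambda$ of the center lie on one walk. The *span* of the cell is the shortest subwalk containing their edges. It has length at most $50\Lambda$ by condition 4. Among the cells with a regular reference particle, the spans have bounded overlap, since these particles are at least $7\Lambda$ apart.

Fix a small constant $\epsilon$. A cell is *good* if all but $\epsilon M$ of its reference set is regular and its span has excess $\omega\le\epsilon M$. There are $O(w/M)$ other cells. The excesses of the good cells sum to $O(w)$, and there are $O(F/M)$ good cells.

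*A good cell votes consistently.* Take regular particles $p,p'$ on distinct edges of the span. Let $\mathrm{err}(p\mid p')\ge0$ be $1$ minus the slope of $d(\cdot,z_{p'})$ on the edge of $p$, taken in the direction leading away from $p'$ along the walk. For fixed $p'$, telescoping gives $\int\mathrm{err}(p\mid p')\,dp\le\omega$. Also,
$$0\le1-A(p,p')\le\mathrm{err}(p\mid p')+\mathrm{err}(p'\mid p).$$
Pairs on a common edge form at most a $1/\rho$ fraction of $R\times R$. Hence $1-A$ has average $O(\epsilon)$ on $R\times R$.

The maximizer $\hat o$ is therefore constant on all but an $O(\epsilon)$ fraction of $R$. Call this constant the *sign* of the cell. The cell votes this sign for a regular particle $p$ unless the average of $\mathrm{err}(p\mid\cdot)$ over the regular part of $R$ is at least $\frac12$. Such particles have measure $O(\omega)$.

*A good cell covers an interval.* The part of the span between its regular reference particles lies in the territory. Beyond them, moving outward by arclength $x$ from one vertex to another raises the average distance to $R$ by at least $(1-2\epsilon)x-\omega$. So on regular particles, the territory agrees with an interval of the span up to measure $O(\omega+M/\rho)$.

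At each point, define $f_j$ as the sign of the oldest good cell whose interval contains it. If there is none, let $f_j=f_{j-1}$.

*Signs.* In a good cell, the score test can only select the sign $+1$, because $\psi_a\ge-\zeta$ on regular particles. It does select it if $\bar\psi\ge(3j+1)\zeta$. In that case $f_j\equiv+1$, as required. Conversely, if the test succeeds, then $\bar\psi\ge(3j-1)\zeta$, so $f_{j-1}\equiv+1$.

Call a good cell *loyal* if $f_{j-1}$ is constant on its span and $o_{j-1}\neq f_{j-1}$ on at most $M/10$ of its regular reference particles. Under either rule of step 4, a loyal cell has the sign of $f_{j-1}$. Regular reference particles belong to $U_j$, so only $O(E_{j-1}/M)$ good cells are not loyal.

The functions $f_j$ and $f_{j-1}$ differ only in the spans of these cells. By bounded overlap, each such cell creates $O(1)$ jumps. Thus $f_j$ has $O(E_{j-1}/M)$ jumps.

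*Errors.* A particle of $U_{j+1}$ with $o_j\ne f_j$ is of one of the following kinds.

- It lies in the territory of a cell that is not good. Each span contains measure $O(GM)$ of $U_{j+1}$, so these particles have measure $O(Gw)$.
- It is one of the exceptions to the vote or to the interval of a good cell. These have measure $O(w+F/\rho)=O(w)$.
- It is uncovered in pass $j$. Then it is counted in $E_{j-1}$, or it lies in the span of a good cell that is not loyal. Each such span contains measure $O(M)$ of $U_j$, so these particles have measure $O(E_{j-1})$.

This proves $E_j\lesssim E_{j-1}+Gw$. We take $f=f_q$. ∎

**Corollary 13.** *For $a\le k<b$, we have $\mathrm{Var}_k(s_J)\lesssim Gw_J$. For $k\in J$, the lift $y_k$ has sign $s_J$ on all heavy particles of $\Gamma_k$ outside a set of measure $O(Gw_J)$.*

*Proof.* The regular particles on an edge of $\Gamma_k$ lie in the subwalk obtained by expanding that edge. Distinct edges give disjoint subwalks, and each edge carries measure at most $M$. So the edges whose subwalk has a jump of $f$ in its interior carry measure $O(Gw)$. On the other edges, $f$ is constant. The heavy particles that are not regular, or that have $s_J\ne f$, have measure $O(Gw)$. This bounds the variance.

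By these bounds and (6), all but $O(Gw)$ of the heavy measure lies on edges with three properties: $f$ is constant, at least $90\%$ of the heavy particles have $s_J=f$, and $|\psi_k-\bar\psi|\le\zeta$.

On such an edge $f\psi_k\ge-(3q+2)\zeta\ge-4^{-i}/20$, because $f=-1$ requires $\bar\psi<(3q+1)\zeta$. The labels $s_J$ contribute at least $0.8\cdot4^{-i}$ to the final score in the direction $f$. All deeper blocks together contribute at most $4^{-i}/3$ in absolute value. So the final score has sign $f$. ∎

### 6.3 Bounding the algorithm's cost

*Proof of Theorem 3.* The root block has waste $O(F)$ by Lemma 9. For a block $J$, consider the ranges from first round to horizon of its children. They lie in $[a,b-1]$ and have bounded overlap. By the monotonicity following (6) and by Corollary 13, the wastes of the children sum to $O(Gw_J+BF/L^2)$. There are $O(L)$ blocks, so induction on the depth gives
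$$\sum_Jw_J\lesssim G^{2n-1}F .$$

A heavy particle *flips* in round $k$ if it is alive in rounds $k-1$ and $k$ and its two lifts have different signs. Apply Corollary 13 to the deepest block $J$ containing both rounds. The flipping particles have measure $O(Gw_J)$. Each block plays this role for at most $B$ rounds. So all flips together have measure
$$O(BG^{2n}F)=O(L^{1/n}F).$$

Suppose that some particle of an old edge $e$ survives round $k$ without flipping. Its drift changes by $\Delta_e-\mathrm{res}_e$, which is less than $0.02$ in absolute value. If the particle is heavy, its two lifts have the same sign and absolute values in $[0.39,0.61]$. If it is not heavy, both lie in $[-0.41,0.41]$. In either case $|z^k_e|<1$, so $z^k_e=0$. If a particle of a new edge survives, its final lift equals its drift, and again $z^k_e=0$.

Thus $z_e^k\neq0$ only if all particles of $e$, which have measure $d_e$, die or flip. Moreover, $|z^k_e|$ exceeds the integer amount removed from $e$ in step 3 by at most a constant. Lemma 9 now gives $\sum_k\|z^k\|\lesssim L^{1/n}F$.

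UPDATE($k$) works in slabs of duration at most $2\rho\alpha_k$, and ORIENT scans edges by date. Up to round $k$, a particle moves by $O(\rho\alpha_k)$. Hence $z^k$ is $O(\ell_{4k+1+c})$-causal.

Use $z^k$ as flow number $4k-3$ of the new plan for $1\le k<H$, and let all other flows be zero. The residuals satisfy the required bounds by Lemma 9. The last one, $P_{H-1}$, is an integer vector of norm less than $1$, so it vanishes. ∎

*Proof of Theorem 1.* For every $n$ and all large $L$, Theorems 2 and 3 and Lemma 2 give a deterministic flow algorithm of cost at most
$$C_nL^{1/2+3/(2n)}\log L\cdot W,$$
where $C_n$ depends only on $n$. For each $L$, choose the best admissible $n$. The resulting bound is at most $R(L)W$ for a nondecreasing function $R(L)=L^{1/2+o(1)}$. Lemma 3 completes the proof. ∎

## 7 Conclusion

The competitive ratio of bipartite matching with delays is $(\log m)^{1/2+o(1)}$, and a deterministic algorithm attains it without knowing the metric. Up to the $o(1)$ in the exponent, a line known in advance is already the hardest case.

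Two questions remain. The first is the exact order of the ratio, since our bound loses a subpolynomial factor of $\log m$ in both the fractional plan and the rounding. The second is whether a simple, polynomial-time algorithm can achieve the same exponent.

## Appendix A: Missing proofs

*Proof of Lemma 1.* For each integer $j$, consider the requests with times in $[(j-1)\lambda,(j+3)\lambda]$. Let the penalty of such a request be the minimum of $\lambda$ and its time distance to the ends of this interval. Let $x_j$ be an optimal integer flow for $p$ on these requests, with these penalties.

Restrict a global optimum for $\|p\|_\lambda$ to the interval. A dropped edge leaves a penalty no larger than its own cost. Each edge and each request meets $O(1)$ intervals. So the local optima sum to $O(\|p\|_\lambda)$.

By averaging, some time $t_j\in[j\lambda,(j+1)\lambda)$ is straddled by at most $(\|x_{j-1}\|+\|x_j\|)/\lambda$ units of $x_{j-1}$ and $x_j$. Let $x$ consist, for each $j$, of the edges of $x_j$ inside $[t_j,t_{j+1})$. On this range the penalty is the full $\lambda$. The residual of $x$ there is that of $x_j$ plus the straddling units. This proves the bound, and all choices look ahead by $O(\lambda)$. ∎

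*Proof of Lemma 3.* First match opposite requests that arrive together at the same location. This does not change $\mathrm{OPT}$.

Let the first remaining batch have $m_0$ requests. Wait for time $\tau_0$, the minimum of $1$, the time to the next arrival, and the least distance between opposite requests of the batch. This costs $m_0\tau_0\le2\,\mathrm{OPT}$. Start with $W=m_0\tau_0$ and a large constant $L$.

Follow the flow algorithm for $(L,W)$, simulated from time zero. Double $L$ when more than $2^{L-1}$ requests have arrived. Double $W$ when the simulated cost would reach $2R(L)W$. After a change, release the difference between the two cumulative flows. Each pair $(L,W)$ then accounts for cost $O(R(L)W)$.

The current prefix can be completed to an input with at most $2^L$ requests and optimum at most $2\,\mathrm{OPT}$. To do so, take each request whose optimal partner is missing, and give it a new partner at its own location just after the current time. Hence $W$ is doubled only while $W<2\,\mathrm{OPT}$. For each of the $O(\log L)$ values of $L$, the costs form a geometric series.

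It remains to turn flows into matches. Let $v$ be the signed indicator of the unmatched requests, and let $p$ be the pending vector. Keep the released flow that has not been used. Its net outflow is $v-p$. Decompose it into cycles and unit paths from the units of $v^+$ and $p^-$ to the units of $v^-$ and $p^+$, allowing trivial paths. Whenever a path joins two unmatched requests, match them and delete the path.

The distance paid is at most the length released. Every request left unmatched is joined to its own unit of $p$, so at most $|p|$ requests are waiting. ∎

*Proof of Lemma 5.* Start with an optimal matching $f$, and process the levels $s=r,\dots,0$. Write $\ell=\ell_s$ and $\Lambda=\rho^{1/2}\ell$. We treat integer flows as multisets of edges. At level $s$, an edge of $f$ has *budget* $d_e+\min(d_e,\ell)$. The total budget will never increase, so $\|f\|\lesssim W'$ throughout.

The edges of $f$ and the reversed edges of $x_s$ decompose into closed trails and trails between residual units of $x_s$. Set aside the $f$-edges longer than $\Lambda$. Cut trails longer than $3\Lambda$ into pieces of length at most $3\Lambda$. This can be done with $O(W'/\Lambda)$ *artificial ends*.

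For a subtrail, let $X$ be the length of its $x_s$-edges, and let $T$ be the sum of $\min(d_e,\ell)$ over its $f$-edges. We apply two moves as long as possible.

- If $T\ge3X+\frac32\ell$, remove the $f$-edges of the subtrail from $f$. Add its $x_s$-edges and one edge joining its ends. This last edge replaces the subtrail in the trail.
- If a whole closed trail has $T>3X$, replace its $f$-edges by its $x_s$-edges and discard the trail.

Both moves preserve $\partial f$. The first changes the budget by at most $3X+\ell-T$, and the second by at most $2X-T$. Both changes are negative. Each move removes edges from the trails, so the process stops.

We now charge the mass $\min(d_e,\ell)$ at each endpoint of each edge of $f$ to $M_s$. An edge copied from $x_s$ is charged to itself. Call an $f$-edge *big* if its length is at least $\ell$. Deleting the big edges splits the trails into sections, possibly empty.

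Cut each section of length at least $3\ell$ into stretches of length between $3\ell$ and $8\ell$. Since no move applies, each stretch has $X\ge3\ell/8$. A shorter section is of one of the following kinds.

- It lies between two distinct big edges, and then $X\ge\ell/6$.
- It forms a closed trail with at most one big edge, and then $X\ge T/3$ for that trail.
- It ends at a residual unit, which has $M_s$-mass $\ell$.
- It ends at an artificial end.

Each stretch or short section has mass $O(\ell)$ to charge, including the endpoints of adjacent big edges. In the closed case this mass is $O(T)$. So we can move the mass by $O(\ell)$ onto a measure bounded by $O(M_s)$. The only exceptions are the mass at artificial ends and at edges set aside, which totals $O(W'/\rho^{1/2})$.

A later level $s'<s$ replaces edges only within pieces of diameter at most $3\rho^{1/2}\ell_{s'}$, and does not increase their total budget. All edges involved are shorter than $\ell_s$. So the final masses $\min(d_e,\ell_s)$ arise from at most twice the present ones, by moves of total length less than $\ell_s$. Integrating $\chi$ against this charging proves the lemma. ∎

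*Proof of Lemma 8.* Root each tree. Let the weight of an edge be the sum of $\langle\partial\theta(z)\rangle$ over the subtree below it. This weight is at least $\langle\theta_e\rangle$. The edges of weight at least $\frac14$ form a subforest with at most $4N$ leaves. Cutting it at its branch points gives at most $8N$ downward paths.

At an interior vertex of such a path, $\theta$ changes modulo $1$ by at most the contribution of that vertex plus the weights of the light subtrees hanging from it. These quantities sum to at most $N$. At most $100N$ further cuts make the variation along each path at most $0.01$.

On an edge of weight less than $\frac14$, the reduced value in the upward direction is the sum of the reduced net outflows below it. So these edges have net outflow of norm at most $2N$. ∎
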